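\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Zero entropy and Bott integrability]{Zero entropy and Bott
integrability for Reeb flows on $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


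\begin{abstract}
We show that a contact structure on a closed $3$-manifold admits a Reeb flow
of zero topological entropy if and only if it admits a Bott-integrable one,
and that this happens precisely when it is supported by a rational open book
whose monodromy has no pseudo-Anosov component. In particular, Reeb flows of
zero entropy exist on graph manifolds only, and there are overtwisted contact
structures all of whose Reeb flows have positive entropy. No non-degeneracy
is assumed. As a step in the proof we show that every Reeb flow on a closed
$3$-manifold has a Birkhoff section.
\end{abstract}

\maketitle

\section{Introduction}
Integrability and the vanishing of topological entropy are two ways of saying
that a flow is simple. For an individual flow the first is much more
restrictive than the second. We are going to see that the contact structure
underlying a $3$-dimensional Reeb flow cannot tell the difference. Earlier
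work, and the sources of our methods, are discussed in
Section~\ref{subsection:literature}.

\subsection{Integrability and entropy}
Throughout, $M$ is a closed, connected, oriented $3$-manifold, $\alpha$ is a
$C^{\infty}$ contact form with $\alpha\wedge\rmd\alpha>0$, and $R$ is its
Reeb vector field. The following notion is due to Geiges, Hedicke and
Sa\u{g}lam~\cite{ghs24}.

\begin{defn}
A \textbf{Bott integral} of $R$ is a Morse--Bott function $f\co M\to\R$ with
$\rmd f(R)=0$, whose critical submanifolds have positive codimension. A
contact structure is \textbf{Bott integrable} if one of its Reeb vector
fields has a Bott integral.
\end{defn}

The main theorem of~\cite{ghs24} states that $M$ carries a Bott-integrable
contact structure if and only if it is a graph manifold. This leaves two
questions. Which contact structures are Bott integrable? And, since
Bott-integrable flows have zero topological entropy by a theorem of
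Paternain~\cite{pate91}, does the vanishing of entropy alone impose the same
restrictions?

\subsection{The main results}
The next theorem answers both questions. Rational open books are open books
whose pages may wrap several times around the binding; see
Definition~\ref{defn:book}.

\begin{thm}
\label{thm:main}
For a contact structure $\xi$ on $M$ the following are equivalent.
\begin{itemize}
\item[(a)] $\xi$ is Bott integrable.
\item[(b)] $\xi$ admits a Reeb flow of zero topological entropy.
\item[(c)] $\xi$ is supported by a rational open book whose monodromy has no
pseudo-Anosov component in its Nielsen--Thurston decomposition.
\end{itemize}
\end{thm}

The proof is completed in Section~\ref{section:book}. In combination with
\cite[Theorem~1.3]{ghs24} we obtain the following strengthening of that
theorem.

\begin{cor}
\label{cor:graph}
There is a Reeb flow of zero topological entropy on $M$ if and only if $M$ is
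a graph manifold. In particular, every Reeb flow on a closed hyperbolic
$3$-manifold has positive entropy.\qed
\end{cor}

By \cite[Theorem~1.2]{ghs25}, an overtwisted contact structure is Bott
integrable exactly when its Euler class is Poincar\'e dual to a graph link,
that is, a link whose exterior is a graph manifold. This gives a second
corollary.

\begin{cor}
\label{cor:ot}
All Reeb flows of an overtwisted contact structure have positive topological
entropy if and only if its Euler class is not Poincar\'e dual to a graph
link.\qed
\end{cor}

Alves, Colin and Honda \cite[Question~1.5]{ach19} asked whether an overtwisted
contact structure can force positive entropy in this sense. The answer is
yes. Examples are all overtwisted structures on manifolds other than graph
manifolds, and the non-integrable ones found in \cite[Section~6]{ghs25} on a
torus bundle.

Most of our work goes into the following result. A \textbf{Birkhoff section}
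is an immersed compact surface with boundary on periodic orbits, whose
interior is embedded and transverse to the flow, and which meets every orbit
segment of some fixed length.

\begin{thm}
\label{thm:birkhoff}
Every Reeb flow on $M$ has a Birkhoff section. If $c_1(\ker\alpha)$ is
torsion, or if the Reeb flow has zero topological entropy, then the contact
form $\alpha$ is supported by a rational open book.
\end{thm}

\begin{rem}
The second statement amounts to a Birkhoff section whose boundary is
everywhere oriented by the flow. We do not know whether this can be achieved
when the entropy is positive and $c_1$ is not torsion.
\end{rem}

Here is the idea. If there is no Birkhoff section, the Hahn--Banach theorem
produces a null-homologous invariant measure $\mu$ that does not link with
periodic orbits. Think of $\mu$ as an exact $2$-form $\rmd\beta$. Formally,
the contact forms $\alpha+t\beta$ all have the same Reeb orbits, with the
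same actions, while their volume grows with~$t$. This contradicts the Weyl
law in embedded contact homology. Since $\mu$ is in general singular, we have
to smooth it, and to bound the spectral invariants from below uniformly in
the smoothing.

\subsection{The literature on entropy and Birkhoff sections}
\label{subsection:literature}
The closest predecessor of Corollary~\ref{cor:graph} is the theorem of Colin,
Dehornoy and Rechtman~\cite{cdr23} that \emph{non-degenerate} Reeb flows on
irreducible manifolds other than graph manifolds have positive entropy.
Classes of tight contact structures that force entropy were found
in~\cite{masc11,alve16,ach19}. Bott integrability has previously been
characterised in the overtwisted case~\cite{ghs25}.

Birkhoff sections were known to exist for generic Reeb flows, by
Contreras--Mazzucchelli~\cite{coma22} and
Colin--Dehornoy--Hryniewicz--Rechtman~\cite{cdhr24}, and for geodesic flows
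of closed orientable Riemannian surfaces~\cite{alma}. Like~\cite{cdhr24}, we
use the theory of Schwartzman and Fried~\cite{schw57,frie82} and linking
numbers with invariant measures, for which see also~\cite{ghys09,bhs21}.
The idea of differentiating spectral invariants and comparing with the Weyl
law comes from Irie~\cite{irie21}. Hutchings~\cite{hutc25} has combined the
Weyl law with an inflation of the contact form near a transverse surface, in
order to find orbits meeting that surface without any genericity assumption.
Our inflation is in the same spirit, but is performed along an arbitrary
null-homologous invariant measure.

Section~\ref{section:zero} rests on theorems of Le Calvez and
Tal~\cite{leta22}, which we apply to annular covers as used
in~\cite{frha12,lesa,leca22}. The construction in Section~\ref{section:book}
is a variant of that of Thurston--Winkelnkemper~\cite{thwi75}. It extends
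\cite[Section~7]{ghs24}; for related contact forms see~\cite{ishi}.

\section{Invariant measures and Birkhoff sections}
\label{section:measures}
In this section we reduce the existence of a Birkhoff section to a statement
about linking numbers.

Write $\phi_u$ for the Reeb flow, $\Omega:=\alpha\wedge\rmd\alpha$, and
$V:=\int_M\Omega$. Measures are finite and non-negative. An invariant measure
$\mu$ has a class $[\mu]\in H_1(M;\R)$, whose value on a closed $1$-form
$\eta$ is $\int\eta(R)\,\rmd\mu$. Since
$\eta(R)\,\Omega=\eta\wedge\rmd\alpha$, we have $[\Omega]=0$.

Periodic orbits are understood to be simple. An orbit of period $T$ is
identified with the invariant measure of mass $T$ that it carries. A
\textbf{cycle} is a finite real combination $\nu=\sum n_j\gamma_j$ of distinct
periodic orbits, and we set $|\nu|:=\sum|n_j|T_j$. If all $n_j\in\N$, we speak
of an \textbf{orbit set} of \textbf{action}~$|\nu|$.

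\subsection{Coordinates near a periodic orbit}
\textbf{Tubular coordinates} along an oriented knot $\gamma$ are an
orientation-preserving identification of a neighbourhood with
\[ (\R\times D^2)/(\theta+T,z)\sim(\theta,Qz),\]
where $Q$ is a rotation and $\gamma=\{z=0\}$ is oriented by $\partial_\theta$.
With $z=r\rme^{\rmi\varphi}$, the forms $\rmd\theta,\rmd r,\rmd\varphi$ are
well defined off~$\gamma$. For a periodic orbit we take $\theta$ to be the
flow parameter along~$\gamma$, and we use two kinds of such coordinates.

In \textbf{Floquet coordinates} we have
\[ R=(1+O(r))\,\partial_\theta+Bz+O(r^2),\]
where $B$ is a constant traceless matrix with real eigenvalues. To find them,
write the linearised return map in a suitable basis as $Q\exp(TB)$, with $B=0$
in the elliptic case and $Q=\pm1$ otherwise, and trivialise the normal bundle
by $\rmd\phi_\theta\circ\exp(-\theta B)$. Then
$\rmd\varphi(R)=q(\varphi)+O(r)$, where $q$ vanishes in the eigendirections
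of~$B$.

\textbf{Fermi coordinates} are given by the normal exponential map of a fixed
Riemannian metric and a parallel normal frame. The linear part of $R$ is then
the normal component of $\nabla R$. Hence, sufficiently close to~$\gamma$,
\begin{equation}
\label{eqn:fermi}
|\rmd\varphi|\leq 2/r\;\;\;\text{and}\;\;\;|\rmd\varphi(R)|\leq C,
\end{equation}
with $C$ independent of~$\gamma$.

\subsection{Linking numbers}
For a link $L$, let $M_L$ be the compact manifold obtained by replacing each
component with the torus of its normal directions. Whichever tubular
coordinates we choose, every class $y\in H^1(M_L;\R)$ has a \textbf{standard}
representative, by which we mean one equal to
\[ \frac{n_\gamma}{2\pi}\,\rmd\varphi+c_\gamma\,\rmd\theta\]
near each component~$\gamma$. We call the constants $n_\gamma$ the
\textbf{weights} of $y$ and set $\partial y:=\sum n_\gamma\gamma$. By the
theorem of Stokes,
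\begin{equation}
\label{eqn:stokes}
\int_My\wedge\rmd\kappa=\int_{\partial y}\kappa
\end{equation}
for all $1$-forms $\kappa$ on~$M$. So $\partial y$ is null-homologous.
Conversely, by duality, every null-homologous real combination of the
components of $L$ equals $\partial y$ for a class $y$ that is unique modulo
$H^1(M;\R)$.

Suppose that $L$ consists of periodic orbits. Then $R$ lifts smoothly
to~$M_L$. Every invariant measure $\mu$ has an invariant lift $\tilde\mu$, and
we define
\[ y(\mu):=\int_{M_L}y(R)\,\rmd\tilde\mu.\]
This is independent of the lift, because on each boundary torus the flow is
the suspension of a circle diffeomorphism, which has a single rotation
number. It depends continuously on~$\mu$, since limits of lifts are lifts. It
does not change when $L$ is enlarged. For a null-homologous cycle
$\nu=\partial y$ and a null-homologous invariant measure $\mu$ we set
$\lk(\nu,\mu):=y(\mu)$.

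\begin{defn}
\label{defn:book}
Consider a non-empty oriented link $L$ and a fibration $p\co M_L\to\R/\Z$
with connected fibres, such that $\rmd p$ is standard, with non-zero weights,
in some tubular coordinates.
\begin{itemize}
\item[(i)] $(L,p)$ is a \textbf{Birkhoff fibration} if $L$ consists of periodic
orbits, oriented by the flow, and $\rmd p(R)>0$ on~$M_L$.
\item[(ii)] $(L,p)$ is a \textbf{rational open book} if all weights are
positive. It \textbf{supports} $\alpha$, and any contact structure isotopic
to $\ker\alpha$, if $L$ consists of periodic orbits, oriented by the flow,
and $\rmd p(R)>0$ on $M\setminus L$; cf.~\cite{bev12}.
\end{itemize}
\end{defn}

The fibres of a Birkhoff fibration project to Birkhoff sections in~$M$.

\begin{lem}
\label{lem:criterion}
Suppose that for every null-homologous invariant probability measure $\mu$
there is a null-homologous cycle $\nu$ with $\lk(\nu,\mu)>0$. Then there is a
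Birkhoff fibration. If $\nu$ can always be chosen with non-negative
coefficients, there is one with positive weights.
\end{lem}

\begin{proof}
Let $\calP$ be the compact convex set of invariant probability measures. The
classes $y$, for all links of periodic orbits, define a convex cone of
continuous affine functions on~$\calP$; for the second statement we admit
non-negative weights only. Suppose that none of these functions is everywhere
positive. By the Hahn--Banach theorem there is a probability measure on
$\calP$ for which they all have non-positive integral. Its barycentre $\mu$
satisfies $y(\mu)\leq0$ for all $y$ in the cone. The cone contains
$H^1(M;\R)$, so $[\mu]=0$, and this contradicts the hypothesis.

Thus, some $y$ is positive on~$\calP$. We discard the components of weight
zero. The remaining link $L$ is non-empty since $[\Omega]=0$. After a small
perturbation and a rescaling, $y$ is a primitive integral class. Averaging a
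representative along the flow for a long time, we achieve $y(R)>0$ on~$M_L$.

It remains to make $y$ standard near each component~$\gamma$. In Floquet
coordinates $\rmd\varphi(R)$ has mean zero on the boundary torus, so
$c_\gamma=y(\gamma)/T>0$. We may take
$B=\left(\begin{smallmatrix}a&-N\\0&-a\end{smallmatrix}\right)$, so that
$q=N\sin^2\varphi-2a\sin\varphi\cos\varphi$. By conjugation, $N$ can be made
arbitrary if $a\neq0$, and arbitrarily small if $a=0$. In this way we arrange
$n_\gamma q/2\pi>-c_\gamma$. Then the standard representative $y_0$ satisfies
$y_0(R)>0$ near the boundary torus. There we write $y=y_0+\rmd f$ and replace
$f$ by $\psi(r)f$, where $\psi$ increases from $0$ near $r=0$ to~$1$. Since
$\rmd r(R)=O(r)$, and $r\psi'(r)$ can be made uniformly small, positivity on
$R$ is preserved. The resulting form is~$\rmd p$.
\end{proof}

\section{Spectral invariants}
\label{section:spectral}
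We now recall what we need from embedded contact homology, and derive an upper
and a lower bound for its spectral invariants.

\subsection{The Weyl law}
Since $c_1(\xi)$ is even, we can fix $\Gamma\in H_1(M;\Z)$ with
$c_1(\xi)+2\,\PD(\Gamma)$ torsion. There are non-zero homogeneous classes
$\sigma_k\in ECH(M,\xi,\Gamma)$, $k\geq0$, with $U\sigma_{k+1}=\sigma_k$;
see~\cite{crhu16,chp19}. Their spectral invariants $c_k(\alpha')$ are defined
for all contact forms $\alpha'=f\alpha$, $f>0$, and have the following
properties.
\begin{itemize}
\item[(S1)] $c_k(\alpha')$ is the action of an orbit set of $\alpha'$ in the
class~$\Gamma$.
\item[(S2)] $c_k(f\alpha)$ is monotone in $f$ and homogeneous under constant
rescaling.
\item[(S3)] $c_k(\alpha)^2/2k\to V$ for $k\to\infty$.
\item[(S4)] If finitely many disjoint closed balls of capacities $r_i$ embed
symplectically into $\bigl((0,1)_s\times M,\rmd(s\alpha')\bigr)$, then
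$c_k(\alpha')\geq\sum d_ir_i$ for all $d_i\in\N_0$ with
$\sum d_i(d_i+1)\leq2k$.
\end{itemize}
For (S1) and (S2) see~\cite{crhu16,irie21}. The Weyl law (S3) is
\cite[Theorem~1.3]{chr15}, and (S4) is the inequality from which its lower
bound is derived in \cite[Section~3]{chr15}. Along a path of contact forms
starting at~$\alpha$ we define $c_k$ by Gray stability.

\subsection{An upper bound}

\begin{lem}
\label{lem:upper}
Let $\alpha_t$, $t\in[0,t_1]$, be a smooth path of contact forms with
$\alpha_0=\alpha$. Let $a,e>0$ and $A>\rme^{at_1}(c_k(\alpha)+et_1)$. Suppose
that for all~$t$, every orbit set $\Theta$ of $\alpha_t$ of class $\Gamma$ and
action at most $A$ satisfies
\[ \int_\Theta\dot\alpha_t<a\int_\Theta\alpha_t+e.\]
Then $c_k(\alpha_{t_1})\leq\rme^{at_1}(c_k(\alpha)+et_1)$.
\end{lem}

\begin{proof}
By compactness, the hypothesis persists under $C^\infty$-small perturbations
of the path, and $c_k$ is continuous. By parametric transversality we may
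therefore assume that $\alpha_t$ is non-degenerate for almost all~$t$,
cf.~\cite{irie21}. The function $c(t):=c_k(\alpha_t)$ is Lipschitz by~(S2).
Consider a non-degenerate parameter $t$ at which $c$ is differentiable and
$c(t)<A$. The orbit sets of action near $c(t)$ for nearby parameters form
finitely many smooth families. So (S1) gives
$c'(t)=\int_\Theta\dot\alpha_t$ for an orbit set $\Theta$ of class $\Gamma$
and action~$c(t)$. Thus $c'<ac+e$ almost everywhere on $\{c<A\}$, and
Gronwall's inequality applies.
\end{proof}

\subsection{A uniform lower bound}
A \textbf{box} of area $a$ and height $h$ for a contact form $\alpha'$ is an
embedding of $(0,a)\times\R/\Z\times(0,h)$ that pulls back $\alpha'$ to
$\rmd x_3+x_1\,\rmd x_2$.

\begin{lem}
\label{lem:lower}
Given finitely many pairs $(a_j,h_j)$ of positive numbers and
$W<\sum a_jh_j$, there is a $k_0$ such that $c_k(\alpha')^2\geq2kW$ for all
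$k\geq k_0$ and all $\alpha'$ that have disjoint boxes of areas at least $a_j$
and heights at least~$h_j$.
\end{lem}

\begin{proof}
The part $\{0<s<1\}$ of the symplectisation of the model boxes has volume
$\sum a_jh_j/2$. By the theorems of Darboux and Vitali, it contains finitely
many disjoint balls with $\sum r_i^2>W$. These do not depend on~$\alpha'$.
Apply (S4) with $d_i=r_i\bigl(2k/\sum_l r_l^2\bigr)^{1/2}-O(1)$.
\end{proof}

\begin{lem}
\label{lem:box}
Let $D$ be an embedded copy of the closed unit disc on which $\rmd\alpha'$ is
an area form of total area~$a$. Suppose that the Reeb flow of $\alpha'$ embeds
$(0,s)\times D$, and that $|\int_I\alpha'|\leq e<s/2$ for all radial segments
$I\subset D$ starting at the centre. Then the image of $(0,s)\times D$
contains a box of area $a$ and height $s-2e$.
\end{lem}

\begin{proof}
Let $G\co D\to[-e,e]$ be given by integrating $\alpha'$ along these segments.
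In flow coordinates, $\alpha'=\rmd(u+G)+F(r,\varphi)\,\rmd\varphi$, where
$F(0,\varphi)=0$, and $\partial_rF>0$ for $r>0$. For $0<r<1$ set
\[ x_1=\frac{aF(r,\varphi)}{F(1,\varphi)},\;\;\;
x_2=\frac1a\int_0^\varphi F(1,\varphi')\,\rmd\varphi',\;\;\;
x_3=u+G-e.\qedhere\]
\end{proof}

\section{Inflation along an invariant measure}
\label{section:inflation}
Throughout this section $\mu$ is a null-homologous invariant probability
measure. We construct smooth $1$-forms $\beta_\eps$ whose differentials
approximate~$\mu$, and we study the Reeb flows of $\alpha+t\beta_\eps$.

\subsection{Preliminary choices}
Fix a positive frame of~$TM$, and the metric for which it is orthonormal. We
scale it so that the injectivity radius exceeds~$2$. Fix a smooth function
$\chi$ equal to $1$ on $[0,1/2]$, to $0$ on $[1,\infty)$, and strictly
decreasing in between.

Also fix a finite union $\Sigma$ of disjoint closed discs transverse to~$R$,
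whose interiors meet every orbit segment of some fixed length. We identify
these discs with round discs in the plane. In flow coordinates, $\Omega$ and
$\mu$ are the products of $\rmd u$ with measures $m_\Omega$ and $m_\mu$
on~$\Sigma$. We choose the radii such that $m_\mu(\partial\Sigma)=0$.

Given $\delta\in(0,1]$, call a periodic orbit $\gamma$ \textbf{heavy} if
$\mu(\gamma)\geq\delta$. There are finitely many heavy orbits~$\gamma_i$, and
\[ \mu=\mu'+\sum a_i\gamma_i\;\;\;\text{with}\;\;\;\mu'(\gamma_i)=0.\]
Fix disjoint tubes $\{r\leq r_0\}$ with Floquet coordinates around
the~$\gamma_i$.

Further parameters $K\geq 1$, $\Lambda\geq0$, $\rho$ and $\eps$ will be chosen
in this order, with $K$ depending only on the choices made so far. The letter
$C$ stands for constants that depend on $\alpha$, $\mu$, the frame, $\chi$ and
$\Sigma$ only. Constants $C_1$ may also depend on $\delta$, the Floquet tubes
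and~$K$, but not on $\Lambda,\rho,\eps$. Since periods are bounded from below,
we have $a_i\leq C$.

\subsection{Smoothing the measure $\mu'$}
For $w\in\R^3$ let $e_w(x'):=\exp_{x'}(w)$, where we use the frame. For $x,x'$
at distance less than~$2$, define $v(x,x')\in\R^3$ by $e_v(x')=x$, and set
\[ R'(x,x'):=\rmd e_w\bigl(R(x')\bigr)\big|_{w=v(x,x')}\in T_xM.\]
Then
\begin{equation}
\label{eqn:Rprime}
|R'-R(x)|\leq C|v|\;\;\;\text{and}\;\;\;\rmd v\bigl(R',R(x')\bigr)=0.
\end{equation}
Let $\sigma_w:=\det(w,\,.\,,\,.\,)/4\pi|w|^3$ be the solid angle form on
$\R^3\setminus\{0\}$. The $3$-form
$\tau_\eps:=-\rmd\bigl(\chi(|w|/\eps)\bigr)\wedge\sigma$ is non-negative with
integral~$1$. For $\eps\leq1$ we write its pull-back under $v(\,.\,,x')$ as
$g_\eps(\,.\,,x')\,\Omega$. This is a probability measure on the $\eps$-ball
around~$x'$, and $g_\eps\leq C\eps^{-3}$. Put
\[ X'_\eps(x):=\int g_\eps(x,x')\,R'(x,x')\,\rmd\mu'(x'),\;\;\;
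\omega_\eps:=i_{X'_\eps}\Omega.\]
As $\eps\to0$, the vector-valued measures $X'_\eps\Omega$ converge weakly
to~$R\mu'$.

For $0<\eps<\rho\leq1$ we define a smooth $2$-form on $M\times M$ and a smooth
$1$-form on $M$ by
\[ P:=\bigl(\chi(|v|/\rho)-\chi(|v|/\eps)\bigr)\,v^*\sigma,\;\;\;
\beta_{\eps,\rho}:=\int\bigl(i_{(0,R)}P\bigr)\big|_{M\times\{x'\}}\,
\rmd\mu'(x').\]
Finally, let $m(x,\rho)$ be the $\mu'$-measure of the set swept out by the
closed $\rho$-ball around $x$ under the flow for times in $[-1,1]$.

\begin{lem}
\label{lem:kernel}
\begin{itemize}
\item[(i)] $\omega_\eps$ is closed, and
$\rmd\beta_{\eps,\rho}=\omega_\eps-\omega_\rho$.
\item[(ii)] For $Z\in T_xM$ we have
$|\beta_{\eps,\rho}(Z)|\leq C\bigl(1+|Z-R|/\eps\bigr)\,m(x,\rho)$.
\item[(iii)] For a straight segment $I\subset\Sigma$ of length at most $\rho$
starting at~$x$, we have $|\int_I\beta_{\eps,\rho}|\leq C\,m(x,2\rho)$.
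\end{itemize}
\end{lem}

\begin{proof}
(i) Since $\mu'$ is invariant, Lie derivatives along $(0,R)$ integrate to
zero. By Cartan's formula, the operation that takes $P$ to $\beta_{\eps,\rho}$
therefore anticommutes with~$\rmd$. By~\eqref{eqn:Rprime} it takes the closed
form $v^*\tau_\eps$ to $-\omega_\eps$. Now use
$\rmd P=v^*(\tau_\eps-\tau_\rho)$.

(ii) By invariance, we may replace the integrand at $x'$ by its mean over the
orbit segment $\phi_u(x')$, $|u|\leq1$. This mean vanishes for $x'$ outside a
set of measure $m(x,\rho)$, so it suffices to bound it by
$C(1+|Z-R|/\eps)$.

Consider the curve $v(u):=v(x,\phi_u(x'))$. By~\eqref{eqn:Rprime} we have
$\rmd v(Z,0)=-\dot v+\rmd v(Z-R',0)$. On the support of $P$ we have
$|v|\geq\eps/2$, and hence $|Z-R'|\leq C(1+|Z-R|/\eps)|v|$. So the integrand is
at most
\[ C\bigl(1+|Z-R|/\eps\bigr)\,\frac{|v\times\dot v|}{|v|^2}.\]
Cut $[-1,1]$ into a bounded number of pieces, on each of which either $|v|$ is
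uniformly bounded from below, or $v$ is uniformly bi-Lipschitz with bounded
second derivative. Only the latter pieces need attention. On such a piece, let
$d$ be the minimum of~$|v|$, and $\ell$ the distance in the parameter from a
point where it is attained. Then $|v|\geq(d+\ell)/C$, and Taylor's formula
gives $|v\times\dot v|\leq C(d+\ell^2)$. The integral of
$(d+\ell^2)/(d+\ell)^2$ over $0\leq\ell\leq2$ is bounded independently of~$d$.

(iii) We argue in the same way with the map $v(l,u):=v(I(l),\phi_u(x'))$. It
is uniformly bi-Lipschitz on small pieces where $|v|$ is small, because
$\Sigma$ is transverse to~$R$. On such a piece the integrand is bounded by
\[ \frac{|\det(v,\partial_lv,\partial_uv)|}{|v|^3}\leq
C\,\frac{d+\ell^2}{(d+\ell)^3},\]
and the integral of this against $\ell\,\rmd\ell$ is again bounded.
\end{proof}

\subsection{The inflated contact forms}
The heavy orbits are smoothed by hand. Near $\gamma_i$ set
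$\chi_\eps:=\chi(r/K\eps)$, and call $\{r\leq K\eps\}$ the \textbf{thin tube}.
Let $\Lambda_1:=\Lambda$, and $\Lambda_i:=0$ for $i>1$. (We shall take
$\Lambda=0$ except in Proposition~\ref{prop:mult}.) The closed form
\[ \omega_1-\sum\frac{a_i}{2\pi}\,\rmd\bigl(\chi(r/r_0)\bigr)\wedge
\rmd\varphi\]
is Poincar\'e dual to $[\mu]=0$, so it has a primitive~$\kappa$, which we fix.
Define
\[ \beta_\eps:=\beta_{\eps,1}+\kappa+\sum\frac{a_i}{2\pi}
\Bigl(\bigl(\chi(r/r_0)-\chi_\eps\bigr)\,\rmd\varphi+
\Lambda_i\chi_\eps\,\rmd\theta\Bigr).\]
This form is smooth, and
\[ \rmd\beta_\eps=\omega_\eps-\sum\frac{a_i}{2\pi}\,\rmd\chi_\eps\wedge
(\rmd\varphi-\Lambda_i\,\rmd\theta)=:i_{X_\eps}\Omega.\]
Here $X_\eps$ is the sum of $X'_\eps$ and non-negative multiples of
$\partial_\theta+\Lambda_i\partial_\varphi$ supported in the thin tubes. We
have $X_\eps\Omega\to R\mu$ weakly.

For $t\in[0,1]$ and small $\eps$ put
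\[ \alpha_t:=\alpha+t\beta_\eps,\;\;\;
Z:=\frac{R+tX_\eps}{\alpha(R+tX_\eps)}.\]
The vector field $Z$ spans the kernel of $\rmd\alpha_t$. Up to a factor that
tends to~$1$, it is a convex combination of $R$, vectors $R'$ with
$|v|\leq\eps$, and, in the thin tubes,
$\partial_\theta+\Lambda_i\partial_\varphi$. Hence $|Z-R|\leq C\eps$ outside
the thin tubes, and $|Z-R|\leq C_1(1+\Lambda)\eps$ inside. In particular,
trajectories of $Z$ converge to those of~$R$, uniformly on bounded time
intervals and in~$t$.

As $\rho\to0$, the number $m(x,\rho)$ decreases to the $\mu'$-measure of an
orbit segment. This is less than~$\delta$, and it is zero on the heavy orbits.
By compactness we can fix $\rho<1$ such that $m(x,2\rho)\leq\delta$
everywhere, and $(1+C_1(1+\Lambda))\,m(x,2\rho)\leq\delta$ on the heavy
orbits. Then Lemma~\ref{lem:kernel} gives, for small~$\eps$,
\begin{equation}
\label{eqn:small}
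|\beta_{\eps,\rho}(Z)|\leq C\delta\;\;\;\text{and}\;\;\;
\Bigl|\int_I\beta_{\eps,\rho}\Bigr|\leq C\delta
\end{equation}
on all of $M$ and for all segments $I\subset\Sigma$ of length at most~$\rho$.
Define a function, independent of~$\eps$, by
\[ b:=(\beta_{\rho,1}+\kappa)(R)+\sum\frac{a_i}{2\pi}\,\chi(r/r_0)\,
\rmd\varphi(R),\]
where the $i$th summand is read as $0$ on~$\gamma_i$. It is continuous off the
heavy orbits, and $|b|\leq C_1$ by Lemma~\ref{lem:kernel}(ii).

\begin{lem}
\label{lem:bounds}
The following hold for sufficiently small $\eps$ and all $t\in[0,1]$.
\begin{itemize}
\item[(i)] On any given compact set disjoint from the heavy orbits,
$|\beta_\eps(Z)-b|\leq C\delta$.
\item[(ii)] Outside the thin tube around $\gamma_1$ we have
$|\beta_\eps(Z)|\leq C_1$. Inside,
\[ -C_1+\frac{a_1\Lambda}{4\pi}\chi_\eps\leq\beta_\eps(Z)\leq
C_1(1+\Lambda).\]
\end{itemize}
\end{lem}

\begin{proof}
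Write $\beta_{\eps,1}=\beta_{\eps,\rho}+\beta_{\rho,1}$. The first summand is
controlled by~\eqref{eqn:small}. The form $\beta_{\rho,1}+\kappa$ does not
depend on~$\eps$, and $Z\to R$. This gives~(i), and reduces (ii) to the terms
coming from the heavy orbits. There the coefficient of $\rmd\varphi$ is
non-negative and supported in $\{r\geq K\eps/2\}$. In that region
$\rmd\varphi(R)$ and $\rmd\varphi(R')$ are bounded by~$C_1$, while
$\rmd\varphi(\partial_\theta+\Lambda_i\partial_\varphi)=\Lambda_i\geq0$.
Finally, $1/2\leq\rmd\theta(Z)\leq2$ in the thin tubes.
\end{proof}

It follows that there is a $t_0\in(0,1]$, independent of $\Lambda$ and~$\rho$,
such that $\alpha_t(Z)\geq1/2$ for $t\leq t_0$ and small~$\eps$. For these
parameters $\alpha_t$ is a contact form with Reeb vector field
$Z/\alpha_t(Z)$.

Periodic orbits of $Z$ have length uniformly bounded from below. So the
Arzel\`a--Ascoli theorem shows that for $\eps\to0$, any sequence of orbit sets
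of the forms $\alpha_{t(\eps)}$, $t(\eps)\leq t_0$, of class $\Gamma$ and
bounded action has a subsequence that converges to an orbit set of $\alpha$ of
class~$\Gamma$.

\subsection{Actions and linking numbers}
In this subsection $\Lambda=0$. The proof of the next lemma determines~$K$.

\begin{lem}
\label{lem:action}
Suppose that periodic orbits $\gamma_\eps$ of $Z$, for parameters
$t(\eps)$, converge to the $n$-fold cover of a periodic orbit $\gamma$ of~$R$.
Then
\[ \limsup_{\eps\to0}\int_{\gamma_\eps}\beta_\eps\leq
n\int_\gamma(b+C\delta)\,\rmd u.\]
\end{lem}

\begin{proof}
If $\gamma$ is not heavy, this follows from Lemma~\ref{lem:bounds}(i). If
$\gamma=\gamma_i$, the same reasoning leaves us with the task of bounding
$\int_{\gamma_\eps}(1-\chi_\eps)\,\rmd\varphi$ by $C\delta$ times the period.

In the rescaled coordinate $\zeta=z/K\eps$, the flow of $Z$ along
$\gamma_\eps$ satisfies
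\[ \dot\zeta=w(u)B\zeta+E(u),\;\;\;0\leq w\leq2,\;\;\;
|E|\leq c/K+o(1)|\zeta|,\]
with $c$ independent of~$K$. The linear flow of $B$ extends smoothly to the
closed disc obtained by radial compactification of the plane, and so does the
function
\[ F:=\bigl(1-\chi(|\zeta|)\bigr)\,\rmd\varphi(B\zeta)=
\bigl(1-\chi(|\zeta|)\bigr)\,q(\varphi).\]
Since $B$ has real eigenvalues, all recurrent points of this flow are fixed,
and $F$ vanishes at them. So the time averages of $F$ tend to zero uniformly.
For large~$S$, the smooth $Q$-invariant function
\[ f:=-\frac1S\int_0^S(S-s)\,F\circ\exp(sB)\,\rmd s\]
on the closed disc therefore satisfies $|F-\rmd f(B\zeta)|\leq\delta$.

The $1$-form $\eta:=(1-\chi(|\zeta|))\,\rmd\varphi-\rmd f$ does not depend
on~$K$. It has Euclidean norm $O\bigl(1/(1+|\zeta|)\bigr)$, and
$|\eta(B\zeta)|\leq\delta$. So we can fix $K$ such that
$|\eta(\dot\zeta)|\leq3\delta$ for small~$\eps$. As $\gamma_\eps$ is closed,
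the integral in question equals $\int_{\gamma_\eps}\eta$.
\end{proof}

\begin{lem}
\label{lem:symmetry}
We have $\int_Mb\,\Omega\geq1-C\delta$, and for every null-homologous
cycle~$\nu$,
\[ \int b\,\rmd\nu\leq\lk(\nu,\mu)+C\delta|\nu|.\]
\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{lem:bounds} with $t=0$ and
\[ \int_M\beta_\eps(R)\,\Omega=\int_M\beta_\eps\wedge\rmd\alpha=
\int_M\alpha\wedge\rmd\beta_\eps=\int_M\alpha(X_\eps)\,\Omega
\longrightarrow1.\]

For the second, write $\nu=\partial y$. We take $y$ to be standard in Floquet
coordinates near the heavy components of~$\nu$, and in Fermi coordinates near
the others. For small~$\eps$, equations \eqref{eqn:stokes} and
\eqref{eqn:small} give
\[ \int b\,\rmd\nu=\int_\nu(\beta_\eps-\beta_{\eps,\rho})\leq
\int_My(X_\eps)\,\Omega+C\delta|\nu|.\]
The contribution of $X_\eps-X'_\eps$ to the last integral tends to
$\sum a_i\,y(\gamma_i)$. This is true also if $\gamma_i$ occurs in~$\nu$, since
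then $y(\partial_\theta)=c_{\gamma_i}=y(\gamma_i)/T_i$.

By weak convergence, the contribution of $X'_\eps$ tends to $y(\mu')$, up to
errors coming from the singular terms $n_\gamma\,\rmd\varphi/2\pi$ in
arbitrarily small tubes $\{r<r_1\}$ around the components $\gamma$ of~$\nu$.
If $\gamma$ is not heavy, then \eqref{eqn:fermi}, \eqref{eqn:Rprime} and
$g_\eps\leq C\eps^{-3}$ yield
\[ \int_{r<r_1}|\rmd\varphi(X'_\eps)|\,\Omega\leq
C\int\!\!\int_{r<r_1}\Bigl(1+\frac{\eps}{r}\Bigr)g_\eps\,\Omega\,\rmd\mu'
\leq C\mu'\bigl(\{r\leq r_1+\eps\}\bigr).\]
The corresponding part of $y(\mu')$ obeys the same bound. Letting first $\eps$
and then $r_1$ tend to zero, we see that the error at $\gamma$ is at most
$C|n_\gamma|\mu'(\gamma)\leq C|n_\gamma|\delta$. If $\gamma$ is heavy, the same
argument applies with $C_1$ in place of~$C$, and the error is zero since
$\mu'(\gamma)=0$. Finally, $\sum|n_\gamma|\leq C|\nu|$.
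\end{proof}

\section{The existence of Birkhoff sections}
\label{section:existence}
We now compare the two bounds of Section~\ref{section:spectral} for the
inflated forms.

\subsection{Every invariant measure links}

\begin{prop}
\label{prop:link}
Let $\mu$ be a null-homologous invariant probability measure, and $\nu_0$ a
cycle representing $-\Gamma$ in $H_1(M;\R)$. Then there is an orbit set
$\Theta$ of class $\Gamma$ with $\lk(\Theta+\nu_0,\mu)>0$.
\end{prop}

\begin{proof}
Suppose not. We use the construction of Section~\ref{section:inflation} with
$\Lambda=0$, a small~$\delta$, and then a small $t\in(0,t_0]$.

\vspace{1mm}

Step 1: The upper bound. By Lemma~\ref{lem:symmetry} there is a constant
$e>0$ such that $\int b\,\rmd\Theta\leq C\delta|\Theta|+e-1$ for all orbit sets
$\Theta$ of $\alpha$ of class~$\Gamma$. Fix $k$ and an action bound~$A$. By
Lemma~\ref{lem:action} and compactness, for small $\eps$ and all
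$t'\in[0,t]$, the orbit sets $\Theta'$ of $\alpha_{t'}$ of class $\Gamma$ and
action at most $A$ satisfy
\[ \int_{\Theta'}\beta_\eps<C\delta\int_{\Theta'}\alpha_{t'}+e.\]
So Lemma~\ref{lem:upper} shows that for each $k$ and all sufficiently
small~$\eps$,
\begin{equation}
\label{eqn:upper}
c_k(\alpha_t)\leq\rme^{C\delta t}\bigl(c_k(\alpha)+et\bigr).
\end{equation}

\vspace{1mm}

Step 2: Boxes over small discs. Let $\Sigma^\circ$ be the open set of interior
points of $\Sigma$ whose first return to $\Sigma$ is an interior point. It has
full measure for $m_t:=m_\Omega+tm_\mu$. The return time $s$ is bounded and
continuous on~$\Sigma^\circ$, with $\int s\,\rmd m_\Omega=V$ and
$\int s\,\rmd m_\mu=1$. For $x\in\Sigma^\circ$ set
\[ h(x):=\int_0^{s(x)}b(\phi_u(x))\,\rmd u-C\delta,\]
except at the finitely many points on heavy orbits, where $h(x):=-C_1$. The
two constants are taken sufficiently large. In particular, $h$ is bounded and
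lower semicontinuous. For small $t$ we have $\inf(s+th)>0$.

Let $\eta>0$ be small, and let $D\subset\Sigma^\circ$ be a sufficiently small
round disc centred at~$x$. We claim that for small~$\eps$, the region swept
out by $D$ under the flow of~$Z$, before its first return to~$\Sigma$,
contains a box for $\alpha_t$ of area $\int_D\rmd\alpha_t$ and height
$s(x)+th(x)-\eta$.

Indeed, the Reeb time along a trajectory of $Z$ is
$\int(1+t\beta_\eps(Z))\,\rmd u$. This is bounded from below by
Lemma~\ref{lem:bounds}, where we use (ii) if $x$ lies on a heavy orbit and (i)
otherwise. Along radial segments of~$D$, the integral of $t\beta_{\eps,\rho}$
is at most $C\delta t$ in absolute value by~\eqref{eqn:small}. All other terms
of $\alpha_t$ are bounded along these segments, uniformly in~$\eps$; note that
$\rmd\varphi$ is bounded along segments issuing transversely from a heavy
orbit. Their integrals thus tend to zero with the radius of~$D$. The claim now
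follows from Lemma~\ref{lem:box}.

As for the area, we have
\[ \liminf_{\eps\to0}\int_D\rmd\alpha_t\geq m_t(\Int D).\]
To see this, fix a small $u_0>0$. The region swept out by $D$ under the flow
of $Z$ in time $u_0$ has measure $u_0\int_D\rmd\alpha_t$ with respect to
$\alpha\wedge\rmd\alpha_t$. For small $\eps$ it contains any given compact
subset of $\phi_{(0,u_0)}(\Int D)$, and $\alpha\wedge\rmd\alpha_t$ converges
weakly to $\Omega+t\mu$.

\vspace{1mm}

Step 3: The lower bound. By the Vitali--Besicovitch covering theorem, we can
cover $\Sigma^\circ$ up to arbitrarily small $m_t$-measure by finitely many
disjoint discs as in Step~2, of arbitrarily small radii and with
$m_t(\partial D)=0$. The corresponding boxes are disjoint. By Fatou's lemma
and the semicontinuity of~$h$, the sum of the products of area and height can
be made larger than any number below
\[ \int(s+th)\,\rmd m_t=V+t+t\int h\,\rmd m_\Omega+t^2\int h\,\rmd m_\mu
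\geq V+2t-C\delta t-C_1t^2,\]
where we have used Lemma~\ref{lem:symmetry}. If $\delta$ and then $t$ are
small, the right-hand side exceeds $V+t$. Our lower bounds for the dimensions
of the boxes do not depend on~$\eps$. So Lemma~\ref{lem:lower} provides a $k_0$
such that
\[ c_k(\alpha_t)^2\geq2k(V+t)\]
for all $k\geq k_0$ and all small~$\eps$.

For each $k\geq k_0$ we can choose an $\eps$ for which \eqref{eqn:upper} holds
as well. Letting $k\to\infty$ and using~(S3), we find
$V+t\leq\rme^{2C\delta t}V$. This is false if $\delta$ was chosen so that
$\rme^{2C\delta}-1<1/V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:birkhoff}, first part]
By (S1) there is an orbit set $\Theta_0$ of class~$\Gamma$.
Proposition~\ref{prop:link} with $\nu_0=-\Theta_0$ and
Lemma~\ref{lem:criterion} yield a Birkhoff fibration. If $c_1(\xi)$ is
torsion, then so is~$\Gamma$. We may then take $\nu_0=0$, and we obtain
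positive weights.
\end{proof}

\subsection{Orbits of high multiplicity}
To obtain positive weights in general, we need a cycle $\nu_0$ with
non-negative coefficients. Call a periodic orbit $\gamma$ \textbf{balanced} if
$\mu(\gamma)>0$ for some null-homologous invariant probability measure~$\mu$.

\begin{prop}
\label{prop:mult}
A balanced orbit occurs with arbitrarily large multiplicity in orbit sets of
class~$\Gamma$.
\end{prop}

\begin{proof}
Suppose that the multiplicity of $\gamma$ is bounded. We use
Section~\ref{section:inflation} with $\delta=\mu(\gamma)$, $\gamma_1=\gamma$,
$t=t_0$, and a large~$\Lambda$.

In a convergent sequence of orbit sets of class~$\Gamma$, those orbits that do
not converge to a cover of $\gamma_1$ eventually avoid its thin tube. The
total length of the others is bounded in the limit, by assumption. So
Lemmas \ref{lem:bounds}(ii) and~\ref{lem:upper} give, for each $k$ and all
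sufficiently small~$\eps$,
\[ c_k(\alpha_{t_0})\leq\rme^{C_1t_0}\bigl(c_k(\alpha)+e_\Lambda\bigr),\]
with $e_\Lambda$ independent of $k$ and~$\eps$. By Lemma~\ref{lem:lower}
and~(S3), if $\alpha_{t_0}$ has a box of area $a$ and height $h$ for all
small~$\eps$, then $ah\leq\rme^{2C_1t_0}V$. This bound is independent
of~$\Lambda$.

Now consider the disc $D=\{\theta=0,\ \chi_\eps\geq3/4\}$ in the thin tube
around~$\gamma_1$. Its $\rmd\alpha_{t_0}$-area is at least $t_0a_1/4$. The
vector field $\partial_\theta+\Lambda\partial_\varphi$ has no radial component,
so $|\rmd r(Z)|\leq C_1\eps$ in the thin tube. Hence the trajectories of $Z$
starting on $D$ stay in $\{\chi_\eps\geq1/2\}$, without returning to~$D$, for a
time $u_0>0$ independent of $\Lambda$ and~$\eps$. By
Lemma~\ref{lem:bounds}(ii), this corresponds to a Reeb time of at least
$u_0t_0a_1\Lambda/8\pi-C_1$.

The integrals of $\alpha_{t_0}$ along radial segments of $D$ are bounded by
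$C_1$ for small~$\eps$. Indeed, $\rmd\theta$ and $\rmd\varphi$ vanish along
them, and Lemma~\ref{lem:kernel}(iii) holds, with a constant~$C_1$, for the
transversal $\{\theta=0\}$ in place of~$\Sigma$. So Lemma~\ref{lem:box} gives
a box of area $t_0a_1/4$ whose height tends to infinity with~$\Lambda$. This
is a contradiction.
\end{proof}

\begin{cor}
\label{cor:balanced}
If every periodic orbit is balanced, then $\alpha$ is supported by a rational
open book that is also a Birkhoff fibration.
\end{cor}

\begin{proof}
Let $\Theta_0=\sum_{j=1}^ln_j\gamma_j$ be an orbit set of class~$\Gamma$.
Choose orbit sets $\Theta_j$ of class $\Gamma$ that contain $\gamma_j$ at least
$(l+1)n_j$ times. The cycle
\[ \nu_0:=\Theta_1+\dots+\Theta_l-(l+1)\Theta_0\]
has non-negative coefficients and class~$-\Gamma$. Apply
Proposition~\ref{prop:link} and Lemma~\ref{lem:criterion}.
\end{proof}

\section{Reeb flows of zero entropy}
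\label{section:zero}
In this section we assume that the Reeb flow has zero topological entropy,
and we show that all periodic orbits are balanced.

\subsection{The monodromy}
Let $(L,p)$ be a Birkhoff fibration, and $L'\supset L$ any link of periodic
orbits. Then $p$ lifts to a fibration of $M_{L'}$ transverse to the flow. Let
$S$ be a fibre, and $f\co S\to S$ the return map.

\begin{lem}
\label{lem:nopA}
The map $f$ has zero entropy, and its isotopy class has no pseudo-Anosov
component.
\end{lem}

\begin{proof}
An ergodic measure of the flow on $M_{L'}$ is carried either by
$M\setminus L'$ or by a boundary torus, and in both cases it has zero entropy.
By the variational principle and Abramov's formula, $f$ has zero entropy. A
pseudo-Anosov component would give exponential growth on $\pi_1(S)$, and hence
positive entropy; see \cite[Expos\'e~10]{flp79}.
\end{proof}

\subsection{Annulus maps}
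Let $g$ be a homeomorphism of the open annulus $\bbA$ isotopic to the identity,
with a chosen lift to the universal cover. Extend $g$ to the sphere obtained
by adding the two ends. There is a \emph{Birkhoff connection} from $z$ to $z'$
if every neighbourhood of $z$ has a forward iterate that meets any given
neighbourhood of~$z'$. Two points lie in the same \emph{Birkhoff recurrence
class} if they lie on a finite cycle of such connections.

Suppose that $g$ has zero entropy on every compact invariant subset of~$\bbA$,
so that it has no topological horseshoe. Le Calvez and Tal
\cite[Theorems A and~B]{leta22} prove the following.
\begin{itemize}
\item[(L1)] Every recurrent point in $\bbA$ has a rotation number, and this is
a continuous function on the set of recurrent points.
\item[(L2)] Periodic points in $\bbA$ that lie in the same Birkhoff recurrence
class of the sphere have the same rotation number.
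\end{itemize}

\begin{lem}
\label{lem:annulus}
Suppose in addition that $g$ is smooth, and that $g^*\lambda-\lambda$ is exact
for a primitive $\lambda$ of an area form on~$\bbA$, of finite or infinite
area. Suppose that $g$ extends to a homeomorphism of a closed annulus with
interior~$\bbA$, with rotation numbers $\varrho_-<\varrho_+$ on the boundary.
Then for every open interval $J\subset(\varrho_-,\varrho_+)$, the recurrent
points with rotation number in $J$ form a set of positive area.
\end{lem}

\begin{proof}
Let $W\subset\bbA$ be an open set that contains a neighbourhood of one end and
misses a neighbourhood of the other. Then $W\setminus g^n(W)$ and
$g^n(W)\setminus W$ have the same area. This follows from exactness if $W$ is
bounded by a smooth circle, and it is unaffected by changing $W$ on a
relatively compact set.

In particular, every essential simple loop meets its image under each~$g^n$.
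For maps with this intersection property, the Poincar\'e--Birkhoff theorem
provides periodic points of all rational rotation numbers in
$(\varrho_-,\varrho_+)$; see \cite[Theorem~2.4]{leca22}. Choose three with
distinct rotation numbers in~$J$. By~(L2), one of them, say~$z$, is not in the
Birkhoff recurrence class of either end.

We claim that in some neighbourhood of $z$ no orbit tends to an end in both
time directions. Otherwise there are ends $E_\pm$, and orbits from $E_-$ to
$E_+$ that pass arbitrarily close to~$z$. This gives connections from $E_-$ to
$z$ and from $z$ to~$E_+$. So there is no connection from $E_+$ to~$E_-$. Then
$E_+\neq E_-$, and the forward orbit $W$ of a small open neighbourhood of
$E_+$ misses a neighbourhood of~$E_-$. As $g(W)\subset W$, the set
$W\setminus g(W)$ has zero area. But a non-empty open set of points near $E_-$
eventually enters~$W$, and is therefore covered by the iterates of
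$W\setminus g(W)$. This contradiction proves the claim.

Almost every point in the dissipative part of the Hopf decomposition visits
each compact set only finitely often, and so tends to an end in both
directions. Hence almost every point near $z$ lies in the conservative part,
and is recurrent. Now apply~(L1).
\end{proof}

\subsection{All orbits are balanced}

\begin{prop}
\label{prop:balanced}
In a Reeb flow of zero entropy every periodic orbit is balanced.
\end{prop}

\begin{proof}
Let $\calV\subset H_1(M;\R)$ be the linear subspace of those classes $F$ for
which both $F$ and $-F$ are classes of invariant measures. Given a periodic
orbit~$\gamma$, it suffices to show that $[\gamma]\in\calV$. Since
$[\Omega]=0$, the restriction of $\Omega$ to any invariant Borel set has its
class in~$\calV$. By the ergodic theorem, the asymptotic cycle of
$\Omega$-almost every point exists and lies in~$\calV$.

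Let $(L,p)$ be a Birkhoff fibration, and $y:=[\rmd p]$. Since $\rmd p(R)$ has a
positive lower bound, (S1) and (S3) give orbit sets $\Theta,\Theta'$ of class
$\Gamma$ with $y(\Theta)\neq y(\Theta')$. Let $L'$ be the union of $L$,
$\gamma$, $\Theta$ and $\Theta'$, and define $f\co S\to S$ as above. By
Lemma~\ref{lem:nopA}, some power $g=f^N$ preserves each boundary circle and is
isotopic to a product $g_0$ of Dehn twists along disjoint curves.

We define a connected graph. If $\chi(S)<0$, we may assume that the twist
curves cut $S$ into pieces of negative Euler characteristic. The vertices are
these pieces and the boundary circles of~$S$. Each twist curve is an edge
between the adjacent pieces, and each boundary circle is joined by an edge to
the piece containing it. If $S$ is an annulus, the graph consists of the two
boundary circles and one edge; if $S$ is a disc, of a single vertex.

To each vertex we assign a class in $H_1(M;\R)$. The mapping torus of $g_0$ is
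an $N$-fold cover of~$M_{L'}$. A piece is assigned the class of the loop traced
out by a point of that piece outside the twist annuli. A boundary circle over
the orbit $\gamma'$ is assigned the class $N[\gamma']/y(\gamma')$.

\vspace{1mm}

Claim: If the classes at the two ends of an edge differ, both lie in~$\calV$.

\vspace{1mm}

Let $c$ be the curve corresponding to the edge, and $\bbA$ the annular cover of
$\Int S$ associated with~$c$. The map $g$ has a lift $\hat g$ to $\bbA$
preserving the ends; choose a further lift to the universal cover. The mapping
torus of $\hat g$ is homotopy equivalent to~$T^2$ and maps to~$M$. There is
thus a class $F_0\in H_1(M;\R)$ such that an orbit segment of $n$ steps and $j$
turns around~$\bbA$, when closed up, has class $nF_0+j[c]$. Put
$F(\varrho):=F_0+\varrho[c]$.

The map $\hat g$ extends to a closed annulus. If $\chi(S)<0$, this is the
Nielsen extension for a hyperbolic metric on $S$ with geodesic boundary; on
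ideal points it agrees with the corresponding lift of~$g_0$. If $S$ is an
annulus, there is nothing to extend. The boundary rotation numbers
$\varrho_\pm$ are such that $F(\varrho_\pm)$ are the classes at the two ends of
the edge. For a boundary circle this holds by definition. For a piece, the lift
of $g_0$ acts on the adjacent lift of that piece, away from the twist annuli,
as a power $c^j$ of the deck transformation. It acts in the same way on the
ideal points of that lift. So the rotation number is~$j$, and the class of the
piece is~$F(j)$.

By assumption, then, $\varrho_-\neq\varrho_+$. The form $\lambda=\alpha|_S$ is
a primitive of an area form on $\Int S$, and $g^*\lambda-\lambda$ is the
differential of the return time. A compact invariant subset of $\bbA$ projects
to $S$ with fibres of bounded cardinality, so it has zero entropy. Thus
Lemma~\ref{lem:annulus} applies to~$\hat g$. The asymptotic cycle of the
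projection of a recurrent point with rotation number~$\varrho$, if it exists,
is a positive multiple of~$F(\varrho)$. It follows that $F(\varrho)\in\calV$
for a dense set of $\varrho$ between $\varrho_-$ and $\varrho_+$, and hence for
all~$\varrho$. This proves the claim.

If the classes at the vertices are not all equal, then by connectedness each of
them occurs at the end of an edge as in the claim, so $[\gamma]\in\calV$. If
they all equal~$F$, then $[\gamma']=y(\gamma')F/N$ for every component
$\gamma'$ of~$L'$. From $[\Theta]=[\Theta']$ and $y(\Theta)\neq y(\Theta')$ we
get $F=0$, and so $[\gamma]=0\in\calV$.
\end{proof}

Together with Corollary~\ref{cor:balanced}, this completes the proof of
Theorem~\ref{thm:birkhoff}.

\section{Integrable Reeb flows on rational open books}
\label{section:book}
It remains to pass from the open book to a Bott integral.

\begin{prop}
\label{prop:book}
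If $\alpha$ is supported by a rational open book $(L,p)$ whose monodromy has no
pseudo-Anosov component, then $\ker\alpha$ is Bott integrable.
\end{prop}

\begin{proof}
Step 1: Decomposition. Let $N$ be the complement of small open tubes
around~$L$, and $S\subset N$ a fibre of~$p$. By the Nielsen--Thurston normal
form, $N$ is a union of connected mapping tori $N_j$ of finite order
diffeomorphisms of compact surfaces with boundary, and of thickened tori. Each
thickened torus joins a boundary component of some $N_j$ either to another
such component or to~$\partial N$. (If $S$ is a disc or an annulus, the
monodromy is isotopic to one of finite order. A reducing annulus whose sides
are exchanged by a power of the monodromy gives an $N_j$ of its own.)

Let $F_j$ be the suspension vector field on~$N_j$, with $\rmd p(F_j)=1$. On a
neighbourhood of each thickened torus there are coordinates $(r,x_1,x_2)$ in
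which $\rmd p$ is a constant combination of $\rmd x_1,\rmd x_2$, and the
adjacent $F_j$ are constant combinations of $\partial_{x_1},\partial_{x_2}$. A
diffeomorphism of $T^2$ that preserves a linear fibration is isotopic through
such maps to an affine one. So we may assume that near $\partial N$ these
coordinates are affinely related to the tubular ones.

\vspace{1mm}

Step 2: The contact form. Choose a $1$-form $\lambda_0$ on $S$ with
$\rmd\lambda_0>0$ that is positive along~$\partial S$. We construct a $1$-form
$\lambda$ on $N$ with $\rmd p\wedge\rmd\lambda>0$ as follows.

On a neighbourhood of a thickened torus we set
$\lambda=h_1(r)\,\zeta+h_2(r)\,\rmd p$. Here $\zeta$ is a constant combination
of $\rmd x_1,\rmd x_2$ independent of~$\rmd p$, with $\zeta=\rmd\theta$ if the
thickened torus meets~$\partial N$. We prescribe $h_1$ at each of the two
boundary tori by requiring that $\lambda$ and $\lambda_0$ have the same integral
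over its intersection with~$S$. Since $\rmd\lambda_0>0$, we can interpolate
these values with $\rmd p\wedge\rmd\lambda>0$. The function $h_2$ is chosen
such that $\lambda(F_j)=0$ near $\partial N_j$, and $h_2=0$ near~$\partial N$.

The components of $S\cap N_j$ are permuted transitively by the finite order
monodromy. So $\lambda$ has the same integral over the boundary of each, and
this integral is positive by Stokes's theorem for~$\lambda_0$. By
\cite[Lemma~3.3]{ghs24}, $\lambda$ extends over $S\cap N_j$ as a primitive of an
area form. We average this extension over the monodromy, and extend it to an
$F_j$-invariant form on $N_j$ with $\lambda(F_j)=0$.

For a large constant~$A$, the form $\alpha':=\lambda+A\,\rmd p$ is a contact
form on~$N$. Near $\partial N$ it equals $h_1(r)\,\rmd\theta+A\,\rmd p$, where
$r$ is now the tubular radius, $h_1>0$, and $h_1'<0$. We extend it over the
tubes as $h_1(r)\,\rmd\theta+h_2(r)\,\rmd p$, with
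\[ h_1,h_2>0,\;\;\;h_1'<0\leq h_2'\;\;\;\text{for $r>0$},\]
and with $h_1=\mathrm{const.}-r^2$ and $h_2=r^2$ near $r=0$. The result is a
smooth contact form $\alpha'$ on $M$ supported by $(L,p)$.

\vspace{1mm}

Step 3: The Bott integral. The Reeb vector field of $\alpha'$ equals $F_j/A$
on~$N_j$. Elsewhere it is tangent to the level sets of~$r$. On the base
orbifold of each $N_j$ choose a Morse function that is a regular function of
$r$ near the boundary and has a rotationally symmetric non-degenerate extremum
at each cone point. Lift it to~$N_j$. Extend it over the thickened tori and the
tubes as a Morse function of~$r$, equal to $\mathrm{const.}\pm r^2$ near~$L$.
This is a Bott integral.

\vspace{1mm}

Step 4: The isotopy. We use Giroux's argument~\cite{giro02,bev12}. The forms
$\alpha^s:=(1-s)\alpha+s\alpha'$ satisfy $\rmd p\wedge\rmd\alpha^s>0$ off~$L$.
Since $L$ consists of positively oriented Reeb orbits of both $\alpha$
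and~$\alpha'$, there is a tubular neighbourhood $U$ of $L$ on which all
$\alpha^s$ are contact, and $\alpha^s\wedge\rmd r\wedge\rmd p>0$ on
$U\setminus L$. Let $\psi(r)$ be non-decreasing, equal to $0$ near~$L$, and
equal to $1$ outside~$U$. For $\alpha^{s,\tau}:=\alpha^s+\tau\psi\,\rmd p$ we
have
\[ \alpha^{s,\tau}\wedge\rmd\alpha^{s,\tau}=\alpha^s\wedge\rmd\alpha^s+
\tau\psi\,\rmd p\wedge\rmd\alpha^s+
\tau\psi'\,\alpha^s\wedge\rmd r\wedge\rmd p.\]
This is positive for $s\in\{0,1\}$ and all $\tau\geq0$, and for all $s$ when
$\tau$ is large. By Gray stability, $\ker\alpha$ is isotopic to $\ker\alpha'$,
and hence Bott integrable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication from (a) to (b) is Paternain's theorem~\cite{pate91}; see
\cite[Section~1.2]{ghs24}. If (b) holds, Proposition~\ref{prop:balanced} and
Corollary~\ref{cor:balanced} give a supporting rational open book, and
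Lemma~\ref{lem:nopA} shows that it is as in~(c). Finally, (c) implies (a) by
Proposition~\ref{prop:book}.
\end{proof}

\end{document}
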